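\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\title{Random peeling orders, lattice triangulations\\ and exact covering systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A lattice triangulation is a triangulation whose vertices have integer coordinates. In 1999, Orevkov asked for the asymptotics of $\log T_d(n)$, where $T_d(n)$ is the number of lattice triangulations of the cube $[0,n]^d$. He found the order of growth for $d=2$. In higher dimensions, the upper and lower bounds differed by a factor $\log n$.

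In this paper, we prove that $\log T_d(n)\sim c_d\,n^d$, with $0<c_d<\infty$, in every dimension. The proof uses a random order, loosely analogous to the peeling orders by which Bonichon, Muller and Tanasa encode higher dimensional floorplans. This yields a general inequality on partitions into pieces of unequal sizes. The same inequality shows that the number of partitions of $\Z$ into $k$ residue classes is exponential in $k$. It is at most $36.02^k$, whereas the earlier upper bound was $\exp(k^{3/2+o(1)})$.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{lattice triangulation} of a $d$-dimensional polytope is a triangulation with all its vertices in $\Z^d$. These objects appear in real algebraic geometry, in the theory of discriminants and in statistical physics. We denote by $T_d(n)$ the number of lattice triangulations of $[0,n]^d$.

Orevkov~\cite{Ore99} asked how $\log T_d(n)$ grows when $d$ is fixed and $n\to\infty$. Elementary arguments place it between constant multiples of $n^d$ and of $n^d\log n$, and he showed that the logarithm can be removed for $d=2$. The planar case was then studied by Anclin~\cite{Anc03} and by Kaibel and Ziegler~\cite{KZ03}. In any dimension, the \emph{regular} triangulations are exponentially bounded, since each is determined by a vector of non-negative integers with sum $O(n^d)$~\cite{GKZ94}. This argument does not apply to the other triangulations, and we know of no improvement of the bound $n^d\log n$ for $d\ge3$.

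A similar gap occurs in number theory. An \emph{exact covering system} of size $k$ is a partition of $\Z$ into $k$ residue classes. We denote by $e_k$ the number of these systems. A system is \emph{natural}~\cite{Por74} if it is obtained from $\{\Z\}$ by repeatedly splitting a class into classes of equal modulus. Goulden, Granville, Richmond and Shallit~\cite{GGRS19} proved that the number of natural systems is asymptotic to $c\rho^kk^{-3/2}$, with $\rho=5.48745\ldots$, and left the enumeration of all systems open. Non-natural systems have a much richer structure, see for example~\cite{KS26}. The best upper bound on $e_k$ that we know of is $\exp\big(O(k^{3/2}/\sqrt{\log k})\big)$. It comes from the enumeration of all minimal covering systems by Balister, Bollob\'as, Morris, Sahasrabudhe and Tiba~\cite{BBMST24}.

Our approach to both questions has a loose analogue in the enumeration of floorplans. Bonichon, Muller and Tanasa~\cite{BMT25}, extending the planar construction of~\cite{ABP06}, remove the blocks of a higher dimensional floorplan one at a time. They show that the resulting \emph{peeling orders} determine the floorplan, so that counting partitions becomes a question about orders. Their orders start from the corners of the bounding box and rely on the tatami condition, which has no counterpart here. We borrow their term, as our order also determines a partition, but we order all the possible blocks, and we do so at random. If every partition is peeled with probability at least $p$, there are at most $1/p$ partitions.

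Random orders have a long history in enumeration. They underlie Radhakrishnan's proof of Br\'egman's theorem~\cite{Rad97} and its extension by Linial and Luria~\cite{LL14}, and random birth times were used for greedy packings by Spencer~\cite{Spe95}. That a few blocks rule out most other candidates is also the principle of the method of Kleitman and Winston~\cite{KW82}. What we add is a choice of the random times that handles blocks of very different sizes and shapes. The resulting inequality (Theorem~\ref{th:main}) only involves the overlaps between pairs of possible blocks.

This inequality has two main consequences. First, a lattice polytope of normalised volume $V$ has at most $C_d^{\,V}$ lattice triangulations, and $n^{-d}\log T_d(n)$ has a finite positive limit (Theorems~\ref{th:dissect} and~\ref{th:limit}). This answers Orevkov's question in every dimension, up to the value of the limit. Second, $e_k^{1/k}$ converges to a finite constant $\kappa$, which is strictly larger than $\rho$ (Theorem~\ref{th:ecs}). We also obtain an exponential bound for partitions of a cube into dyadic boxes. The results are collected in Table~\ref{tab:summary}.

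\begin{table}[ht]
\centering
\begin{tabular}{|l|l|l|}
\hline
Objects & Case treated earlier & General case\\
\hline\hline
Lattice triangulations of $[0,n]^d$ & $d=2$, or regular & $\exp\big((c_d+o(1))n^d\big)$\\
\hline
Exact covering systems of size $k$ & natural & $(\kappa+o(1))^k$, $\kappa<36.02$\\
\hline
Dyadic floorplans with $k$ blocks & $d=2$, equal areas & at most $d^{O(k\log\log d)}$\\
\hline
\end{tabular}
\caption{The three families of partitions and their numbers.}
\label{tab:summary}
\end{table}

\section{Preliminaries and definitions}

In this section, we describe a setting that contains the three families above, and we define peeling orders in this setting. Logarithms are natural, and $\#S$ is the cardinality of a set $S$.

\subsection{Pieces and partitions}

Let $\Omega$ be a space with a finite measure, and write $|X|$ for the measure of $X\subseteq\Omega$. Let $\F$ be a finite family of subsets of $\Omega$ of positive measure, called \emph{pieces}. Two pieces \emph{overlap} if their intersection has positive measure.

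\begin{definition}
A \emph{partition} is a set $\T\subseteq\F$ of pairwise non-overlapping pieces whose union has full measure in $\Omega$. Its elements are called \emph{blocks}. For a piece $X$, we denote by $\T(X)$ the set of blocks that overlap $X$.
\end{definition}

For two pieces $X$ and $N$, we put
\[
\varphi(X,N)=\frac{|X\cap N|}{|X|}.
\]
For every partition $\T$ and every piece $X$, one has
\begin{equation}\label{eq:sum}
\sum_{N\in\T(X)}\varphi(X,N)=1 .
\end{equation}
In particular $\T(X)$ is not empty. If $X$ is a block, then $\T(X)=\{X\}$.

\begin{example}\label{ex:lattice}
Let $\Omega$ be a $d$-dimensional polytope with vertices in $\Z^d$. The measure is the \emph{normalised volume}, that is, $d!$ times the Euclidean volume. The pieces are the \emph{lattice simplices} in $\Omega$, meaning the $d$-dimensional simplices with vertices in $\Z^d$. Their normalised volumes are positive integers. We call the partitions \emph{dissections}. Every lattice triangulation is a dissection, but the simplices of a dissection need not meet face to face.
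\end{example}

\begin{example}\label{ex:ecs}
Let $\Omega=\Z/L\Z$ with the uniform probability measure. The pieces are the residue classes whose modulus divides $L$. The partitions are the exact covering systems whose moduli all divide $L$.
\end{example}

\subsection{Peeling orders}

A total order on $\F$ prescribes a way of dismantling $\Omega$. We remove the first piece, then the first piece that fits in what is left, and so on. The following definition says that this procedure removes exactly the blocks of $\T$.

\begin{definition}
A total order on $\F$ is a \emph{peeling order} of the partition $\T$ if every piece $X\notin\T$ comes after at least one block of $\T(X)$.
\end{definition}

\begin{example}
Take $L=4$ in Example~\ref{ex:ecs}, and any order that begins with
\[
4\Z,\qquad 2\Z,\qquad 1+2\Z,\qquad 2+4\Z .
\]
The class $2\Z$ no longer fits when its turn comes, and the other three are removed. This is a peeling order of $\{4\Z,\ 1+2\Z,\ 2+4\Z\}$.
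\end{example}

\begin{lem}\label{lem:unique}
A total order on $\F$ is a peeling order of at most one partition.
\end{lem}
\begin{proof}
Suppose that it is a peeling order of two distinct partitions $\T$ and $\T'$. Let $X$ be the first piece that belongs to exactly one of them, say $X\in\T'\setminus\T$. Some block $N\in\T(X)$ comes before $X$. By the choice of $X$, the piece $N$ also belongs to $\T'$. So $\T'$ contains two distinct overlapping blocks, which is impossible.
\end{proof}

\section{Overlaps and main theorem}

We now state the inequality from which all our bounds follow. Let $\gamma=0.5772\ldots$ be Euler's constant. For an integer $K\ge1$, put
\[
A_K=(K-1)!\;e^{(K-1)\gamma}.
\]

\begin{thm}\label{th:main}
Let $K\ge1$ be an integer, let $\beta\ge0$ be a real number, and let $a:\F\to(0,\infty)$. Suppose that every piece $N$ satisfies
\begin{equation}\label{eq:hyp}
\sum_{X\in\F}a(X)\,\varphi(X,N)^{K+1}\left(\frac{|X|}{|N|}\right)^{\beta}\le1 .
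\end{equation}
Then
\[
\sum_{\T}\ \prod_{N\in\T}\frac{a(N)}{A_K}\le 1,
\]
where the sum runs over all partitions.
\end{thm}

\begin{remark}
In~\eqref{eq:hyp}, the power of $\varphi$ damps the pieces that lie mostly outside $N$, and the power $\beta$ damps those that are much smaller than $N$. The theorem is thus useful when few pieces resemble a given one. Neither the size of $\F$ nor the shape of $\Omega$ enters the bound.
\end{remark}

The proof is given in Section~\ref{sec:proof}. It does not depend on the next two sections.

\section{Lattice triangulations in dimension \texorpdfstring{$d$}{d}}

In this section we work in the setting of Example~\ref{ex:lattice}, and we put $D=d(d+1)$. We first count the simplices that have a large overlap with a given one. We then deduce the upper bound and the existence of the limit.

\subsection{Simplices overlapping a given simplex}

A lattice simplex may be very long and thin. The next estimate does not depend on its shape.

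\begin{lem}\label{lem:overlap}
Let $N$ be a lattice simplex and let $0<s\le1$. The number of lattice simplices $X$ with $\varphi(X,N)\ge s$ is at most $(4d/s)^{D}\,|N|^{d+1}$.
\end{lem}
\begin{proof}
Let $v_0,\dots,v_d$ be the vertices of $N$. We use the affine coordinates $\lambda_1,\dots,\lambda_d$ defined by $x=v_0+\sum_i\lambda_i(v_i-v_0)$. Ratios of volumes can be computed in these coordinates, and $0\le\lambda_i\le1$ on $N$.

Let $X$ satisfy $\varphi(X,N)\ge s$, and fix $i$. Let $W$ be the length of the interval $\lambda_i(X)$. Among the sections of $X$ by hyperplanes on which $\lambda_i$ is constant, take one of largest $(d-1)$-dimensional volume $M$. By convexity, $X$ contains the two cones over this section whose apexes minimise and maximise $\lambda_i$ on $X$. Hence the volume of $X$ is at least $MW/d$. The volume of $X\cap N$ is at most $M$, because $0\le\lambda_i\le1$ there. It follows that $W\le d/s$. Since $X$ meets $N$, it lies in the parallelepiped
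\[
\Pi=\{\,-d/s\le\lambda_i\le1+d/s\ \text{ for all } i\,\}.
\]

The vectors $v_i-v_0$ generate a sublattice of index $|N|$ in $\Z^d$. On each coset of this sublattice, every $\lambda_i$ is constant modulo $1$. It therefore takes at most $2+2d/s\le4d/s$ values on the points of the coset that lie in $\Pi$. So $\Pi$ contains at most $(4d/s)^d|N|$ points of $\Z^d$, and $X$ is determined by $d+1$ of them.
\end{proof}

\subsection{The upper bound}

\begin{thm}\label{th:dissect}
Let $d\ge1$ and $C_d=(3d)^{3d(d+1)}$. A $d$-dimensional lattice polytope of normalised volume $V$ has at most $C_d^{\,V}$ dissections. In particular, it has at most $C_d^{\,V}$ lattice triangulations.
\end{thm}
\begin{proof}
Put $B=(D+1)(4d)^D$. By Lemma~\ref{lem:overlap}, every lattice simplex $N$ satisfies
\[
\sum_{X\in\F}\varphi(X,N)^{D+1}
=\int_0^1(D+1)s^D\,\#\{X\in\F:\varphi(X,N)\ge s\}\,ds
\le B\,|N|^{d+1}.
\]
This is condition~\eqref{eq:hyp} for
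\[
K=D,\qquad \beta=d+1,\qquad a(X)=B^{-1}|X|^{-(d+1)}.
\]
Writing $C=A_DB$, Theorem~\ref{th:main} gives
\[
\sum_{\T}\ \prod_{N\in\T}\frac1{C\,|N|^{d+1}}\le1 .
\]
Each $|N|$ is a positive integer, so $|N|\le2^{|N|-1}$. As $C\ge2^{d+1}$, we get $C|N|^{d+1}\le C^{|N|}$. The volumes of the blocks add up to $V$, so every term of the sum is at least $C^{-V}$. There are thus at most $C^V$ dissections. Finally, $e^\gamma<2$ and $D+1\le3d^2$ give
\[
C\le(D+1)^D\,2^D(4d)^D\le(24d^3)^D\le C_d. \qedhere
\]
\end{proof}

\subsection{Existence of the limit}

\begin{thm}\label{th:limit}
For every $d\ge2$, the limit $c_d=\lim_{n\to\infty}n^{-d}\log T_d(n)$ exists, and
\[
2^{-d}\log2\ \le\ c_d\ \le\ d!\,\log C_d .
\]
\end{thm}
\begin{proof}
The cube $[0,n]^d$ has normalised volume $d!\,n^d$, so the upper bound is given by Theorem~\ref{th:dissect}. The rest follows from two standard constructions.

\emph{Adding a layer.} Consider a triangulated box and one of its facets $F$. Order the vertices that lie in $F$, and give each prism $\sigma\times[0,1]$ over a simplex $\sigma$ of $F$ its staircase triangulation. This extends the triangulation to the layer $F\times[0,1]$. Doing this once in each direction shows that $T_d(n+1)\ge T_d(n)$.

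\emph{Gluing cubes.} Let $S$ be a set of lattice triangulations of $[0,m]^d$ that all agree on the boundary. Cut $[0,qm]^d$ into $q^d$ cubes of side $m$, and fold it onto $[0,m]^d$ by reflections in the cutting hyperplanes. In each small cube, pull back an arbitrary element of $S$. These triangulations agree on common faces, so
\begin{equation}\label{eq:glue}
T_d(qm)\ge(\#S)^{q^d}.
\end{equation}

Apply Theorem~\ref{th:dissect} in dimension $d-1$ to the $2d$ facets of $[0,m]^d$. The boundary has at most $\exp(bm^{d-1})$ lattice triangulations, where $b$ depends only on $d$. We can thus choose $S$ with $\#S\ge T_d(m)\exp(-bm^{d-1})$. By monotonicity and~\eqref{eq:glue},
\[
\liminf_{n\to\infty}\frac{\log T_d(n)}{n^d}\ \ge\ \frac{\log T_d(m)}{m^d}-\frac bm
\]
for every $m$. Taking the upper limit in $m$ proves that $c_d$ exists.

For the lower bound, take a triangulation of $[0,2]^d$ that uses only the corners, together with its stellar subdivision at the centre. These two triangulations agree on the boundary, so~\eqref{eq:glue} gives $T_d(2q)\ge2^{q^d}$.
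\end{proof}

\begin{remark}
A triangulation is \emph{unimodular} if all its simplices have normalised volume $1$. Both constructions preserve this property. The limit therefore exists and is finite for unimodular triangulations too, which is the case considered in the plane in~\cite{Anc03,KZ03}.
\end{remark}

\section{Exact covering systems and dyadic floorplans}

By the Chinese remainder theorem, a residue class is a product of $p$-adic intervals, one for each prime $p$. An exact covering system is thus a partition into boxes, in a dimension that may grow with its size. We first treat these systems, and then the analogous partitions in a fixed dimension.

\subsection{Exact covering systems}

We use the following result. Here $\mu$ is the M\"obius function.

\begin{thm}[\cite{GGRS19}]\label{th:natural}
The generating function $G(x)$ of natural exact covering systems, counted by size, is the compositional inverse of $\sum_{n\ge1}\mu(n)x^n$. Its coefficients are asymptotic to $c\rho^kk^{-3/2}$, where $c>0$ and $\rho=5.48745\ldots$
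\end{thm}

\begin{example}\label{ex:13}
The following classical system has size $13$:
\[
2,4\ (\mathrm{mod}\ 6),\quad 1,3,7,9\ (\mathrm{mod}\ 10),\quad 0\ (\mathrm{mod}\ 15),\quad 5,6,12,18,24,25\ (\mathrm{mod}\ 30).
\]
Its moduli have no common factor, so it is not natural.
\end{example}

\begin{thm}\label{th:ecs}
Let
\[
C=\frac{2e^{2\gamma}\,\zeta(3/2)^2}{\zeta(3)}<36.02 .
\]
Then $e_k\le C^k$ for every $k\ge1$. Moreover, $\kappa=\lim_{k\to\infty}e_k^{1/k}$ exists and satisfies $\rho<\kappa\le C$. In particular, the proportion of natural systems among all systems of size $k$ is exponentially small.
\end{thm}
\begin{proof}
\emph{The upper bound.} We work in the setting of Example~\ref{ex:ecs}, with $K=3$ and $\beta=5/2$. Let $N$ be a class of modulus $m$. For another modulus $m'$, put
\[
g=\gcd(m,m'),\qquad u=m/g,\qquad v=m'/g .
\]
The integers $u$ and $v$ are coprime, and they determine $m'$. Exactly $v$ classes $X$ of modulus $m'$ meet $N$. Each of them has $\varphi(X,N)=1/u$ and $|X|/|N|=u/v$. Hence
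\[
\sum_{X\in\F}\varphi(X,N)^4\left(\frac{|X|}{|N|}\right)^{5/2}
\le\sum_{\gcd(u,v)=1}v\,u^{-4}\left(\frac uv\right)^{5/2}
=\sum_{\gcd(u,v)=1}(uv)^{-3/2}
=\frac{\zeta(3/2)^2}{\zeta(3)} .
\]
So~\eqref{eq:hyp} holds for the constant function $a=\zeta(3)/\zeta(3/2)^2$. Since $A_3=2e^{2\gamma}$, Theorem~\ref{th:main} gives $\sum_\T C^{-\#\T}\le1$, where $\T$ runs over the systems whose moduli divide $L$. This holds for every $L$, and any finite set of systems has a common $L$. Hence $e_k\le C^k$.

\emph{The limit.} Placing one system on the even integers and another on the odd integers shows that $e_{k+l}\ge e_ke_l$. By Fekete's lemma, $\kappa$ exists.

\emph{The strict inequality.} Let $E(x)=\sum_ke_kx^k$, and let $P(x)$ be the generating function of the systems whose moduli have greatest common divisor $1$. A system whose moduli are all divisible by $n$ amounts to $n$ systems, one on each class modulo $n$. Such systems are counted by $E(x)^n$. M\"obius inversion gives $P=\sum_n\mu(n)E^n$, so that $E=G\circ P$ by Theorem~\ref{th:natural}.

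All these series have non-negative coefficients, so the identity $E(x)=G(P(x))$ holds in $[0,\infty]$ for $x\ge0$. The system $\{\Z\}$ and Example~\ref{ex:13} give $P(x)\ge x+x^{13}$. Choose $x<1/\rho$ such that $x+x^{13}>1/\rho$. The radius of convergence of $G$ is $1/\rho$, so $E(x)=\infty$. Hence $\kappa\ge1/x>\rho$.
\end{proof}

\subsection{Dyadic floorplans}

A \emph{dyadic box} is a product of $d$ intervals of the form $[i2^{-j},(i+1)2^{-j})$, with $i$ and $j$ integers. A \emph{dyadic floorplan} is a partition of $[0,1)^d$ into finitely many dyadic boxes. Lagarias, Spencer and Vinson~\cite{LSV02} counted the planar ones with blocks of equal area. Their recurrence uses the existence of a cut through the whole square, and such a cut need not exist when $d\ge3$.

\begin{cor}
Let $h=\lceil\log_2(2d+1)\rceil$. There are at most $(eA_{2h})^k$ dyadic floorplans of dimension $d$ with $k$ blocks. As $d\to\infty$, one has $eA_{2h}=d^{O(\log\log d)}$.
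\end{cor}
\begin{proof}
Take as pieces the dyadic boxes in $[0,1)^d$ whose sides have length at least $2^{-L}$, and put $K=2h$, $\beta=h+1$ and $a=1/e$. Apart from the constant $a$, the sum in~\eqref{eq:hyp} is a product over the $d$ axes.

On one axis, the interval of a box $X$ that overlaps $N$ may be equal to that of $N$, which contributes $1$. It may be its ancestor $j\ge1$ levels up, which contributes $2^{-j(K+1)}2^{j\beta}=2^{-jh}$. Or it may be one of its $2^j$ descendants $j\ge1$ levels down, which together contribute $2^j2^{-j\beta}=2^{-jh}$. The factor for this axis is thus at most $1+2/(2^h-1)\le1+1/d$. The product is at most $e$, and Theorem~\ref{th:main} applies for every $L$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

This section is devoted to Theorem~\ref{th:main}. The argument has three steps.
\begin{itemize}
\item We give each piece a random time, and we order the pieces by their times.
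\item We bound from below the probability that this order is a peeling order of a given partition. To do so, we compare the times of the blocks with exponential variables.
\item We bound the cost of excluding the other pieces by a sum over pairs of pieces, which is controlled by~\eqref{eq:hyp}.
\end{itemize}

Let $w(X)=|X|^{\beta/K}$. The times $(\theta_X)_{X\in\F}$ are independent positive random variables with
\[
\Prob(\theta_X>t)=\exp\left(-\frac{a(X)\,\big(w(X)\,t\big)^K}{K!}\right),\qquad t\ge0 .
\]
They are almost surely distinct, so they define a total order on $\F$. The law of this order does not depend on any partition. For a partition $\T$, let $p(\T)$ be the probability that it is a peeling order of $\T$. By Lemma~\ref{lem:unique},
\begin{equation}\label{eq:total}
\sum_\T p(\T)\le1 .
\end{equation}
For a piece $X$, we also put
\[
w_\T(X)=\sum_{N\in\T(X)}w(N).
\]

\begin{lem}\label{lem:prob}
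For every partition $\T$, one has
\[
p(\T)\ \ge\ \left(\prod_{N\in\T}\frac{e\,a(N)}{A_K}\right)
\exp\left(-\sum_{X\in\F}a(X)\left(\frac{w(X)}{w_\T(X)}\right)^{K}\right).
\]
\end{lem}
\begin{proof}
For a block $N$, the variable $s_N=w(N)\theta_N$ has density
\begin{equation}\label{eq:density}
\frac{a(N)\,s^{K-1}}{(K-1)!}\,\exp\left(-\frac{a(N)\,s^K}{K!}\right),\qquad s>0 .
\end{equation}
For any piece $X$, let
\[
\tau_X=\min_{N\in\T(X)}\frac{s_N}{w(N)}
\]
be the first time of a block that overlaps $X$. The order is a peeling order of $\T$ exactly when $\theta_X>\tau_X$ for all $X\notin\T$. Given the times of the blocks, these events are independent, and the one for $X$ has probability $\exp\big(-a(X)(w(X)\tau_X)^K/K!\big)$.

If $X$ is a block, then $w(X)\tau_X=s_X$, so the same expression is the exponential factor in~\eqref{eq:density}. Therefore
\[
p(\T)=\int_{(0,\infty)^\T}\ \prod_{N\in\T}\frac{a(N)\,s_N^{K-1}}{(K-1)!}\
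\exp\left(-\sum_{X\in\F}\frac{a(X)\,\big(w(X)\tau_X\big)^K}{K!}\right)\prod_{N\in\T}ds_N .
\]

We now multiply and divide by $\prod_Ne^{-s_N}$. This gives $p(\T)=\E\,e^Z$, where under $\E$ the $s_N$ are independent exponential variables of mean $1$, and
\[
Z=\sum_{N\in\T}\left(\log\frac{a(N)}{(K-1)!}+(K-1)\log s_N+s_N\right)
-\sum_{X\in\F}\frac{a(X)\,w(X)^K\,\tau_X^K}{K!}.
\]
One has $\E\,s_N=1$ and $\E\log s_N=-\gamma$. Moreover, $\tau_X$ is the minimum of independent exponential variables of rates $w(N)$, for $N\in\T(X)$. It is thus exponential of rate $w_\T(X)$, and $\E\,\tau_X^K=K!/w_\T(X)^K$. Hence
\[
\E Z=\sum_{N\in\T}\log\frac{e\,a(N)}{A_K}-\sum_{X\in\F}a(X)\left(\frac{w(X)}{w_\T(X)}\right)^K .
\]
The result follows from Jensen's inequality $\E\,e^Z\ge e^{\E Z}$.
\end{proof}

\begin{lem}\label{lem:convex}
For every partition $\T$ and every piece $X$, one has
\[
\left(\frac{w(X)}{w_\T(X)}\right)^{K}\le\sum_{N\in\T}\varphi(X,N)^{K+1}\left(\frac{|X|}{|N|}\right)^{\beta}.
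\]
\end{lem}
\begin{proof}
For $N\in\T(X)$, put $\varphi_N=\varphi(X,N)$ and $y_N=\varphi_N^{-1}\,(|N|/|X|)^{\beta/K}$. Then
\[
\frac{w_\T(X)}{w(X)}=\sum_{N\in\T(X)}\varphi_N\,y_N .
\]
By~\eqref{eq:sum}, the $\varphi_N$ add up to $1$. The function $y\mapsto y^{-K}$ is convex on $(0,\infty)$, so
\[
\Big(\sum_N\varphi_Ny_N\Big)^{-K}\le\sum_N\varphi_N\,y_N^{-K}
=\sum_N\varphi_N^{K+1}\left(\frac{|X|}{|N|}\right)^{\beta}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Let $\T$ be a partition. Multiply the inequality of Lemma~\ref{lem:convex} by $a(X)$, sum over $X$, and apply~\eqref{eq:hyp} to each block. This gives
\[
\sum_{X\in\F}a(X)\left(\frac{w(X)}{w_\T(X)}\right)^{K}\le\#\T .
\]
By Lemma~\ref{lem:prob}, we get $p(\T)\ge\prod_{N\in\T}a(N)/A_K$. Summing over $\T$ and using~\eqref{eq:total} completes the proof.
\end{proof}

\section*{Concluding remarks}

We have found the order of growth of $\log T_d(n)$ and of $\log e_k$, but not the constants $c_d$ and $\kappa$. Our bound on $c_d$ is certainly far from the truth, and in the plane it is much weaker than those given by planar methods. For covering systems, the identity $E=G\circ P$ suggests that $e_k\sim c'\kappa^kk^{-3/2}$ for some $c'>0$. A proof would require a much better bound on the number of systems whose moduli have no common factor.

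The lattice was used only to count the simplices that overlap a given one, and to bound their volumes from below. It would be interesting to know whether every finite set of points in $\mathbb{R}^d$ has at most exponentially many triangulations with $k$ simplices, with a base that depends only on $d$.

\begin{thebibliography}{99}

\bibitem{ABP06} E. Ackerman, G. Barequet and R. Y. Pinter. A bijection between permutations and floorplans, and its applications. \emph{Discrete Appl. Math.} 154 (2006), 1674--1684.

\bibitem{Anc03} E. E. Anclin. An upper bound for the number of planar lattice triangulations. \emph{J. Combin. Theory Ser. A} 103 (2003), 383--386.

\bibitem{BBMST24} P. Balister, B. Bollob\'as, R. Morris, J. Sahasrabudhe and M. Tiba. The structure and number of Erd\H{o}s covering systems. \emph{J. Eur. Math. Soc.} 26 (2024), 75--109.

\bibitem{BMT25} N. Bonichon, T. Muller and A. Tanasa. Higher dimensional floorplans and Baxter $d$-permutations. arXiv:2504.01116, 2025.

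\bibitem{GKZ94} I. M. Gelfand, M. M. Kapranov and A. V. Zelevinsky. \emph{Discriminants, Resultants, and Multidimensional Determinants}. Birkh\"auser, 1994.

\bibitem{GGRS19} I. P. Goulden, A. Granville, L. B. Richmond and J. Shallit. Natural exact covering systems and the reversion of the M\"obius series. \emph{Ramanujan J.} 50 (2019), 211--235.

\bibitem{KS26} S. Kadosh and O. Schnabel. Prime factorization and the structure of exact covering systems. arXiv:2611.39050, 2026.

\bibitem{KZ03} V. Kaibel and G. M. Ziegler. Counting lattice triangulations. In \emph{Surveys in Combinatorics 2003}, London Math. Soc. Lecture Note Ser. 307, 277--307.

\bibitem{KW82} D. J. Kleitman and K. J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.} 41 (1982), 167--172.

\bibitem{LSV02} J. C. Lagarias, J. H. Spencer and J. P. Vinson. Counting dyadic equipartitions of the unit square. \emph{Discrete Math.} 257 (2002), 481--499.

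\bibitem{LL14} N. Linial and Z. Luria. An upper bound on the number of high-dimensional permutations. \emph{Combinatorica} 34 (2014), 471--486.

\bibitem{Ore99} S. Yu. Orevkov. Asymptotic number of triangulations with vertices in $\Z^2$. \emph{J. Combin. Theory Ser. A} 86 (1999), 200--203.

\bibitem{Por74} \v{S}. Porubsk\'y. Natural exactly covering systems of congruences. \emph{Czechoslovak Math. J.} 24 (1974), 598--606.

\bibitem{Rad97} J. Radhakrishnan. An entropy proof of Bregman's theorem. \emph{J. Combin. Theory Ser. A} 77 (1997), 161--164.

\bibitem{Spe95} J. Spencer. Asymptotic packing via a branching process. \emph{Random Structures Algorithms} 7 (1995), 167--172.

\end{thebibliography}

\end{document}
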